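\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Kdim}{Kdim}
\DeclareMathOperator{\codim}{codim}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\newtheorem*{defn}{Definition}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
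\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\let\le=\leqslant \let\ge=\geqslant

\begin{document}

\title[Induced modules and Krull dimension]{Induced modules and Krull dimension\\ for Iwasawa algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact $p$-adic analytic group and let $H$ be a closed subgroup whose Lie algebra is rigid; for example, it may be any subalgebra containing a Cartan subalgebra. We prove that every subquotient of the permutation module $K[[G/H]]$, in characteristic $p$ or $0$, is built from submodules of modules induced from finite dimensional representations of intermediate subgroups. It follows that the Krull dimension of $K[[G/H]]$ is the length of a longest chain of subalgebras between the Lie algebras of $H$ and $G$. The Krull dimension conjecture predicts the same formula for the mod $p$ Iwasawa algebra itself. We show that this conjecture is false for every $p$.
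\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

\subsection{One-sided ideals in Iwasawa algebras}\label{s0.1}
Let $G$ be a compact $p$-adic analytic group with Lie algebra $\fg$, and let $\Omega_G$ be its completed group algebra over $\Fp$. Several questions in the survey of Ardakov and Brown \cite{AB} ask how far the ideals of $\Omega_G$ are accounted for by the subgroups of $G$. Ardakov, Wei and Zhang \cite{AWZ} ruled out reflexive two-sided ideals for groups of Chevalley type by exploiting their invariance under conjugation, and this approach was taken further in \cite{AW2} and \cite{A3}.

For one-sided ideals the basic problem is the \emph{Krull dimension conjecture} \cite[Question D]{AB}: is the Krull dimension of $\Omega_G$ always equal to the greatest length $\lambda(\fg)$ of a chain of subalgebras of $\fg$? Ardakov \cite{A1} proved that it lies between $\lambda(\fg)$ and $\dim G$, and obtained a positive answer when $\fg$ is soluble, $\mathfrak{sl}_2(\Qp)$ or $\mathfrak{sl}_3(\Qp)$. A more recent upper bound is due to Timmins \cite{T}.

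In this paper we prove a structure theorem for the modules generated by vectors with a large stabiliser. It shows that the conjectured formula holds for a wide class of permutation modules. We also show that the formula fails for $\Omega_G$ itself.

\subsection{Definitions}\label{s0.2}
The prime $p$ is arbitrary, and $G$ has dimension $r\ge1$. Closed subgroups $H,L$ have Lie algebras $\fh,\fl$, and codimensions are taken in $\fg$. The coefficient field $K$ is either a finite extension of $\Qp$, with ring of integers $\cO$ and residue field $k$, or a finite field of characteristic $p$, in which case $K=\cO=k$. We write
\[\cO G:=\varprojlim\cO[G/N],\qquad KG:=K\otimes_{\cO}\cO G,\]
with $N$ running over the open normal subgroups. These rings are noetherian. All modules are left modules. The functor $\Ind_H^G:=KG\otimes_{KH}-$ is exact, and we put $K[[G/H]]:=\Ind_H^GK$. The Krull dimension $\Kdim M$ is the deviation of the lattice of submodules of $M$ \cite[Chapter 6]{MR}.

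Let $\fh$ be a subalgebra of $\fg$. We denote by $\lambda(\fg,\fh)$ the greatest length of a chain of subalgebras from $\fh$ to $\fg$. A vector $v$ in a $KG$-module is \emph{$\fh$-finite} if $KH\cdot v$ is finite dimensional for some closed subgroup $H$ with Lie algebra $\fh$. We call $\fh$ \emph{rigid} if
\[\{x\in\fg:[\fh,x]\subseteq\fl\}=\fl\quad\text{for every subalgebra }\fl\supseteq\fh.\]
The following subalgebras are rigid (\S\ref{s1.5}):
\begin{enumerate}[(i)]
\item those containing a Cartan subalgebra, such as parabolic and Levi subalgebras;
\item maximal subalgebras that are not ideals;
\item those that act semisimply on $\fg$ and contain their centraliser, such as symmetric subalgebras of a semisimple Lie algebra.
\end{enumerate}

\subsection{Main results}\label{s0.3}
Our main theorem applies in particular to $V=K[[G/H]]$.

\begin{thmA}
Let $\fh$ be rigid and let $V$ be a $KG$-module generated by finitely many $\fh$-finite vectors. Then every subquotient of $V$ has a finite filtration in which each factor embeds in a module $\Ind_L^GW$, where $L$ is a closed subgroup with $\fl\supseteq\fh$ and $W$ is a finite dimensional $KL$-module.
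\end{thmA}

\begin{thmB}
If $\fh$ is rigid, then $\Kdim K[[G/H]]=\lambda(\fg,\fh)$.
\end{thmB}

\begin{cor}
Let $G=\exp(\cL)$ be a uniform pro-$p$ group.
\begin{enumerate}[(a)]
\item If $\fh$ is any maximal subalgebra of $\fg$ and $H=\exp(\fh\cap\cL)$, then every non-zero submodule of $K[[G/H]]$ has finite codimension.
\item Let $\fg$ be split semisimple, let $\ft\subseteq\fb$ be a split Cartan subalgebra and a Borel subalgebra, and let $T=\exp(\ft\cap\cL)$. Then the lattice of left ideals of $\Omega_G$ normalised by $T$ has deviation $\dim\fb+\dim\ft$.
\end{enumerate}
\end{cor}

The closest earlier result is \cite[Theorem D]{A3}, which is part (a) in characteristic $p$ for a maximal parabolic subgroup of the second congruence subgroup of $\SL_n(\Zp)$. When $G=A\rtimes H$ with $A$ abelian, the submodules of $k[[G/H]]$ are the $H$-invariant ideals of $kA$, for which there are the rigidity theorems of Chai \cite{C} and Ardakov \cite[\S8.1]{A3}. For the diagonal subgroup of $G\times G$ the submodules are the two-sided ideals, so (a) also covers the reflexive ideals considered in \cite{AWZ} when $\fg$ is simple.

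The number in (b) is the conjectured Krull dimension of an Iwasawa algebra of Chevalley type. We do not know whether it is the deviation of the lattice of all left ideals. For general $G$ the conjecture has a negative answer, and so the hypothesis in Theorem B cannot be dropped.

\begin{thmC}
Let $D$ be the quaternion division algebra over $\Qp$ and let $G$ be an open subgroup of $\SL_1(D)$. Then $\Kdim\Omega_G=3$, whereas $\lambda(\fg)=2$.
\end{thmC}

Finally we apply Theorem A to invariant linear forms. An \emph{admissible representation} $\pi$ means an admissible smooth representation if $K$ is finite, and an admissible Banach representation \cite{ST} otherwise. Its continuous dual is $\pi^*$, and irreducible means topologically irreducible.

\begin{thmD}
Let $\cG$ be the group of rational points of a quasi-split connected reductive group over a finite extension of $\Qp$, and let $\pi$ be an irreducible admissible representation of $\cG$. Suppose that $\pi^*$ contains a non-zero $\fh$-finite vector for some rigid subalgebra $\fh$ of the $\Qp$-Lie algebra of $\cG$. Then $\pi$ is a quotient of the continuous induction of a finite dimensional representation of a parabolic subgroup.
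\end{thmD}

Thus an infinite dimensional supercuspidal representation of a quasi-split semisimple group has no non-zero continuous linear form invariant under a maximal torus or a symmetric subgroup.

\subsection{An outline of the paper}
Section 1 treats the multiplicity of a module as a function of a lattice in $\fg$, and shows that an $\fh$-finite generator makes this function almost constant in the direction of $\fh$. This estimate takes the place of the derivations used in \cite{AWZ}. In Section 2 we apply Clifford's theorem repeatedly to attach a closed subgroup $L$ to a critical module, and we use the estimate to locate $\fh$ inside $\fl$. Theorems A and B are proved in Section 3. Section 4 constructs the counterexample, using only \S\S\ref{s1.1}--\ref{s1.2}. Section 5 contains the proof of Theorem D.

\section{Preparatory results}

\subsection{Lattices and uniform subgroups}\label{s1.1}
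We recall some standard facts from \cite[Chapters 4 and 9]{DDMS}. Fix an open normal uniform subgroup $G_0=\exp(\cL)$ of $G$ and put $G_n:=\exp(p^n\cL)$. Then $\cL$ is $\Ad(G)$-stable and $[G_m,G_n]\subseteq G_{m+n}$.

A $\Zp$-submodule $\cA$ of $\cL$ is \emph{powerful} if $[\cA,\cA]\subseteq p\cA$, with $4\cA$ in place of $p\cA$ when $p=2$. In that case $\exp(\cA)$ is a uniform subgroup, topologically generated by the exponentials of any spanning set of $\cA$. This correspondence preserves indices. For a subalgebra $\fh$ we write $\fh_0:=\fh\cap\cL$, which is powerful. A \emph{lattice} is a compact open $\Zp$-submodule $\cA$ of $\fg$; for large $m$, the lattice $p^m\cA$ is contained in $\cL$ and is powerful.

If $L$ is a closed subgroup then $L\cap G_n=\exp(p^n\fl_0)$ for large $n$. Hence
\begin{equation}\label{1.1.1}\tag{1.1.1}
[G:LG_n]\ \text{ is a constant multiple of }\ p^{n\codim\fl}\ \text{ for large }n.
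\end{equation}

\subsection{Dimension and multiplicity}\label{s1.2}
Let $U$ be an open uniform subgroup of $G$ and let $\fm_U$ be the augmentation ideal of $kU$. The associated graded ring of $kU$ is a polynomial ring in $r$ variables \cite[Theorem 7.24]{DDMS}, so the Artin--Rees lemma holds for $\fm_U$ \cite[Chapter II]{LvO}. The kernel $\omega_m$ of $kU\to k[U/U^{p^m}]$ is generated by the elements $(u-1)^{p^m}$. Its graded ideal contains the $p^m$-th powers of the variables, and so
\begin{equation}\label{1.2.1}\tag{1.2.1}
\fm_U^{(N+r-1)p^m}\subseteq\omega_m^N\subseteq\fm_U^{Np^m}\qquad(N\ge1).
\end{equation}

Let $M\ne0$ be a finitely generated $KU$-module. A \emph{reduction} of $M$ is a module $\overline M=k\otimes_{\cO}M^\circ$, where $M^\circ$ is a finitely generated $\cO U$-submodule spanning $M$. For large $N$, $\dim_k\overline M/\fm_U^N\overline M$ is a polynomial in $N$. Its degree $d(M)$ is the \emph{dimension} of $M$, and its leading coefficient is $e_U(M)/d(M)!$ for a positive integer $e_U(M)$. We put $d(0)=-1$. Thus $d(M)\le0$ if and only if $\dim_KM<\infty$; we reserve the words ``finite dimensional'' for this property.

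Fix $d\ge0$, consider only modules with $d(M)\le d$, and redefine $e_U(M)$ to be zero when $d(M)<d$. By Artin--Rees, $e_U$ is additive on short exact sequences of $kU$-modules. If $\varpi$ generates the maximal ideal of $\cO$ and $\varpi M_1^\circ\subseteq M_2^\circ\subseteq M_1^\circ$, then both reductions are built from $M_1^\circ/M_2^\circ$ and $M_2^\circ/\varpi M_1^\circ$. It follows that $d(M)$ and $e_U(M)$ are independent of the reduction, and that $e_U$ is additive on $KU$-modules.

By \eqref{1.2.1}, the coinvariants $\overline M_{U^{p^m}}$ have dimension of order $p^{md(M)}$ over $k$. Hence $d(M)$ does not depend on $U$, and it is defined for finitely generated modules over any open subgroup of $G$. For such a module and a lattice $\cA$ we put
\[e(M,\cA):=p^{-md}e_{\exp(p^m\cA)}(M)\qquad(m\text{ large}).\]

\begin{lem}
\begin{enumerate}[(a)]
\item The number $e(M,\cA)$ is independent of $m$, and $e(M,p\cA)=p^de(M,\cA)$.
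\item If $d(M)=d$, $\cA$ is powerful and $\exp(\cA)$ is contained in the group acting on $M$, then $e(M,\cA)\ge1$.
\item The upper and lower limits of $d!\,p^{-md}\dim_k\overline M_{\exp(p^m\cA)}$ as $m\to\infty$ lie between $e(M,\cA)$ and $r^de(M,\cA)$.
\item If $\cA\subseteq\cB$ are lattices, then $e(M,\cA)\le r^d[\cB:\cA]\,e(M,\cB)$.
\end{enumerate}
\end{lem}

\begin{proof}
Letting $N\to\infty$ in \eqref{1.2.1} gives $e_{U^{p^m}}(M)=p^{md}e_U(M)$, which proves (a) and (b). Taking $N=1$ and letting $m\to\infty$ gives (c). By Nakayama's lemma $\overline M$ is generated over $kU$ by $\dim_k\overline M_U$ elements. So $\dim_k\overline M_{U'}\le[U:U']\dim_k\overline M_U$ for every open subgroup $U'$ of $U$, and (d) follows from (c).
\end{proof}

\subsection{The effect of an $\fh$-finite generator}\label{s1.3}
Fix an integer $a$ with $p^a>r$. It is essential that the constants in the next result do not depend on $n$ or on the module.

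\begin{prop}
Let $\fh$ be any subalgebra, and let $V$ be a $KG_n$-module generated by an $\fh$-finite vector $v$. Let $S$ be a subquotient of $V$ with $d(S)\le d$. Then
\[e(S,\cA)\le r^de(S,\cA+\fh_0)\]
for every lattice $\cA$ containing $p^{n-a}\cL$.
\end{prop}

\begin{proof}
Put $V^\circ=\cO G_n\cdot v$ and $\fm=\fm_{G_n}$. Choose $H\le G_n$ with Lie algebra $\fh$ such that $KH\cdot v$ is finite dimensional. Then $\cO H\cdot v$ is a compact torsion-free $\cO$-module of finite rank, so it is finitely generated over $\cO$. Hence the image $\overline v$ of $v$ in $\overline V$ is fixed by an open subgroup of $H$.

Let $m$ be large and let $h\in\exp(p^m\fh_0)$, so that $h$ fixes $\overline v$. For $g\in G_n$ we have
\[hg\overline v=(hgh^{-1}g^{-1})g\overline v,\]
and the commutator lies in $G_{m+n}=G_n^{p^m}$. By linearity and continuity, $(h-1)\overline V\subseteq\fm^{p^m}\overline V$.

Write $S=V_1/V_2$, and form reductions using $V_1\cap V^\circ$ and its image in $S$. Then $\overline V_1$ is a submodule of $\overline V$ that maps onto $\overline S$. By Artin--Rees there is a constant $c$, independent of $m$, such that for large $m$
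\[(h-1)\overline V_1\subseteq\overline V_1\cap\fm^{p^m}\overline V\subseteq\fm^{p^m-c}\overline V_1\subseteq\fm^{rp^{m-a}}\overline V_1.\]
By \eqref{1.2.1}, $(h-1)\overline S$ therefore vanishes in the coinvariants of $\overline S$ under $G_{n+m-a}$. This group is contained in $\exp(p^m\cA)$. Now $\exp(p^m(\cA+\fh_0))$ is topologically generated by $\exp(p^m\cA)$ and the elements $h$, so
\[\overline S_{\exp(p^m\cA)}=\overline S_{\exp(p^m(\cA+\fh_0))}\]
for large $m$. Apply Lemma \ref{s1.2}(c) to both sides.
\end{proof}

\subsection{Induced modules}\label{s1.4}
Let $L$ be a closed subgroup and let $X\subseteq G/L$ be open and closed. Regard elements of $KG$ as measures on $G$, and let $\epsilon_X$ be the operator that restricts a measure to the preimage of $X$. It commutes with right multiplication by $KL$, so it acts on every module $\Ind_L^GW$. It is $KG_n$-linear for large $n$. In characteristic $p$, parts (a) and (b) below are essentially \cite[Theorem A]{A2} and \cite[Lemma 11.1]{AW1}.

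\begin{lem}
Let $W\ne0$ be a finitely generated $KL$-module.
\begin{enumerate}[(a)]
\item A submodule of $\Ind_L^GW$ that is stable under all $\epsilon_X$ equals $\Ind_L^GW'$ for a submodule $W'$ of $W$.
\item $d(\Ind_L^GW)=d(W)+\codim\fl$.
\item Every non-zero submodule $N$ of $\Ind_L^GW$ satisfies $d(N)\ge\codim\fl$. If equality holds, then $N\subseteq\Ind_L^GW'$ with $W'$ finite dimensional.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Taking preimages, we may assume that $W=(KL)^s$. Let $I$ be the intersection of our submodule with $(\cO G)^s$. Like every submodule of $(\cO G)^s$, it is closed. Choose a continuous section $\gamma:G/L\to G$ and define $\rho:G\to L$ by $\rho(g)=\gamma(gL)^{-1}g$. For $\mu\in(\cO G)^s$ we have
\[\rho_*\mu=\lim\sum_i\gamma(x_i)^{-1}\epsilon_{X_i}\mu,\qquad\mu=\lim\sum_i\gamma(x_i)\,\rho_*(\epsilon_{X_i}\mu),\]
where the limits are over finer and finer partitions $\{X_i\}$ of $G/L$, with $x_i\in X_i$. The first formula shows that $\rho_*I\subseteq I\cap(\cO L)^s$. The second then shows that $I\cap(\cO L)^s$ generates $I$.

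(b) The module $kG\otimes_{kL}\overline W$ is a reduction of $\Ind_L^GW$. Its $G_m$-coinvariants have dimension $[G:LG_m]\dim_k\overline W_{L\cap G_m}$. Now use \eqref{1.1.1}.

(c) The largest $KG_n$-submodule of dimension at most $d(N)$ is $G$-stable, so it is independent of $n$. It is therefore stable under every $\epsilon_X$, and we can apply (a) and (b) to it.
\end{proof}

\subsection{Rigid subalgebras}\label{s1.5}
Rigidity says that $\fg/\fl$ has no non-zero $\fh$-invariants whenever $\fl\supseteq\fh$. A subalgebra containing a rigid subalgebra is rigid, and a rigid subalgebra is its own normaliser.

Let us check the examples in \S\ref{s0.2}. A Cartan subalgebra $\fh$ is the Fitting null component of $\fg$ under $\fh$, so the null component of $\fg/\fl$ is zero. In case (ii) we need only consider $\fl=\fh$, which is its own normaliser. In case (iii) every invariant in $\fg/\fl$ lifts to the centraliser of $\fh$, which lies in $\fl$.

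\begin{lem}
Let $\fh$ be rigid and let $L$ be a closed subgroup. Then there are only finitely many $gL\in G/L$ with $\fh\subseteq\Ad(g)\fl$.
\end{lem}

\begin{proof}
This set is compact, so we show that each of its points is isolated. After conjugating $L$ we may assume that the point is $L$ itself. Let $\mathfrak c$ be a linear complement to $\fl$. The nearby points are $\exp(y)L$ with $y\in\mathfrak c$ small. Suppose that $e^{-\ad y_i}\fh\subseteq\fl$ for a sequence of non-zero $y_i\in\mathfrak c$ tending to $0$. After rescaling by powers of $p$, a subsequence converges to a non-zero $y\in\mathfrak c$. Since $\fh\subseteq\fl$, the linear terms give $[y,\fh]\subseteq\fl$. This contradicts rigidity.
\end{proof}

\section{Critical modules and Clifford towers}

\subsection{The quotient category}\label{s2.1}
Fix $d\ge0$. For an open subgroup $U$, let $\cC(U)$ be the category of finitely generated $KU$-modules of dimension at most $d$, modulo those of dimension less than $d$. By additivity of multiplicities, all its objects have finite length, and $e(-,\cA)$ is defined on it. Conjugation, restriction to open subgroups and induction from open subgroups are exact and preserve dimension, so they pass to these categories.

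A module of dimension $d$ is \emph{pure} if it has no non-zero submodule of smaller dimension. It is \emph{critical} if it is pure and is simple in $\cC(U)$. Any two non-zero submodules of a critical module have non-zero intersection. Every non-zero finitely generated module has a critical submodule, for some value of $d$: choose a non-zero submodule of least dimension, and among these one of least multiplicity.

\subsection{Clifford towers}\label{s2.2}
We identify induction and coinduction from open subgroups.

\begin{prop}
Let $M$ be a critical $KG$-module of dimension $d$. There are a closed subgroup $L$ and critical modules $M_n$ over the groups $L_n:=LG_n$, for $n\ge0$, with the following properties.
\begin{enumerate}[(a)]
\item There are embeddings $M\to\Ind_{L_0}^GM_0$ and $M_n\to\Ind_{L_{n+1}}^{L_n}M_{n+1}$ whose cokernels have dimension less than $d$.
\item In $\cC(G_n)$, $M_n$ is a direct sum of copies of a simple object $S_n$, whose isomorphism class is fixed by $L$.
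\item $e(M_n,\cL)=e(M,\cL)/[G:L_n]$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with $L_{-1}=G$ and $M_{-1}=M$. Suppose that we have an open subgroup $L_{n-1}\supseteq G_n$ and a critical $KL_{n-1}$-module $M_{n-1}$. Choose a simple subobject $S_n$ of $M_{n-1}$ in $\cC(G_n)$. As in Clifford's theorem, the sum of its $L_{n-1}$-translates is $L_{n-1}$-stable, so it is all of $M_{n-1}$. Hence $M_{n-1}$ is semisimple in $\cC(G_n)$, and $L_{n-1}$ permutes its isotypic components transitively.

Let $L_n\supseteq G_n$ be the stabiliser in $L_{n-1}$ of the class of $S_n$. Let $N$ be the largest $KG_n$-submodule of $M_{n-1}$ that does not have $S_n$ as a composition factor in $\cC(G_n)$. Then $M_n:=M_{n-1}/N$ is a pure $KL_n$-module representing the $S_n$-isotypic component. The natural map
\[M_{n-1}\longrightarrow\Ind_{L_n}^{L_{n-1}}M_n=\bigoplus_{g\in L_{n-1}/L_n}M_{n-1}/gN\]
is an isomorphism in $\cC(G_n)$. It is injective because $M_{n-1}$ is pure. Also $M_n$ is simple in $\cC(L_n)$, because its induction is simple.

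If $n\ge1$ then $M_{n-1}$ is a sum of copies of $S_{n-1}$ in $\cC(G_{n-1})$. Clifford's argument applied to $S_{n-1}$ shows that $G_{n-1}$ already permutes the $G_n$-isotypic components transitively. So $L_{n-1}=L_nG_{n-1}$, and therefore $L_n=L_mG_n$ for all $m\ge n\ge0$. By compactness $L_n=LG_n$, where $L:=\bigcap_mL_m$. This proves (a) and (b). In $\cC(G_n)$, $M$ is a sum of $[G:L_n]$ conjugates of $M_n$. Since $\cL$ is $\Ad(G)$-stable, (c) follows.
\end{proof}

We call $(L,(M_n))$ a \emph{Clifford tower} for $M$.

\subsection{Attached subalgebras}\label{s2.3}
Fix a Clifford tower for $M$.

\begin{defn}
A subalgebra $\fh$ is \emph{attached} to the tower if, for all large $n$, some $KG_n$-module generated by an $\fh$-finite vector has a subquotient of dimension $d$ that is isomorphic to $S_n$ in $\cC(G_n)$.
\end{defn}

The next theorem is the central step of the paper. It does not require rigidity.

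\begin{thm}
Let $\fh$ be attached to the tower and put $\fk:=\sum_{l\in L}\Ad(l)\fh$. Then $\fk$ is an ideal of $\fl$, and
\[\codim\fl\le d\le\codim\fk.\]
\end{thm}

\begin{proof}
Let $n$ be large. We write $\ll$ for an inequality up to a constant factor independent of $n$. Since $L$ fixes the class of $S_n$, each $\Ad(l)\fh$ is attached. Since $M_n$ is a sum of copies of $S_n$, Proposition \ref{s1.3} gives
\begin{equation}\label{2.3.1}\tag{2.3.1}
e(M_n,\cA)\le r^de(M_n,\cA+\Ad(l)\fh_0)\qquad(l\in L,\ \cA\supseteq p^{n-a}\cL).
\end{equation}
By Proposition \ref{s2.2}(c) and \eqref{1.1.1},
\begin{equation}\label{2.3.2}\tag{2.3.2}
0<e(M_n,\cL)\ll p^{-n\codim\fl}.
\end{equation}
We apply Lemma \ref{s1.2} to three families of lattices.

First, $G_n$ acts on $M_n$, so $1\le e(M_n,p^n\cL)\ll p^{n(d-\codim\fl)}$. Hence $\codim\fl\le d$.

Second, choose $l_1,\dots,l_s\in L$ such that $\cB:=\sum_i\Ad(l_i)\fh_0$ spans $\fk$. Using \eqref{2.3.1} $s$ times and then Lemma \ref{s1.2}(d), we obtain
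\begin{align*}
p^{(n-a)d}e(M_n,\cL)=e(M_n,p^{n-a}\cL)&\ll e(M_n,p^{n-a}\cL+\cB)\\
&\ll p^{n\codim\fk}e(M_n,\cL).
\end{align*}
Hence $d\le\codim\fk$.

Third, choose $b\ge a$ with $\exp(p^b\fl_0)\subseteq L$, and put $\cA_n=p^b\fl_0+p^n\cL$. This lattice is powerful, and $\exp(\cA_n)$ lies in the group $L_n$ acting on $M_n$. Moreover $p^{n-a}\cL\subseteq p^{-a}\cA_n\subseteq\cL$. Therefore
\begin{align*}
1\le e(M_n,\cA_n)=p^{ad}e(M_n,p^{-a}\cA_n)&\ll e(M_n,p^{-a}\cA_n+\fh_0)\\
&\ll p^{n\codim(\fl+\fh)}e(M_n,\cL).
\end{align*}
By \eqref{2.3.2} this forces $\codim(\fl+\fh)\ge\codim\fl$, so $\fh\subseteq\fl$. Thus $\fk$ is an $\Ad(L)$-stable subspace of $\fl$, and hence an ideal.
\end{proof}

\section{Proofs of Theorems A and B}

\subsection{Critical subquotients}\label{s3.1}
A Clifford tower describes $M$ as an induced module only up to errors of smaller dimension, and only from open subgroups. Rigidity allows us to induce from $L$ itself.

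\begin{prop}
Let $\fh$ and $V$ be as in Theorem A. Let $M$ be a critical subquotient of $V$ and let $(L,(M_n))$ be any Clifford tower for $M$. Then
\begin{enumerate}[(a)]
\item $\fl$ contains a $G$-conjugate of $\fh$, and $d(M)=\codim\fl$;
\item some non-zero submodule of $M$ embeds in $\Ind_L^GW$ for a finite dimensional $KL$-module $W$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $d=d(M)$. Replacing $V$ by a quotient, we may assume that $M\subseteq V$. Let $E_n$ be an injective hull of the $KL_n$-module $M_n$. Coinduction preserves injectives, so the embedding in Proposition \ref{s2.2}(a) extends to a map $E_n\to\Ind_{L_{n+1}}^{L_n}E_{n+1}$. This map is injective because $M_n$ is essential in $E_n$. We may therefore form the $KG$-module
\[E:=\bigcup_n\Ind_{L_n}^GE_n,\qquad\text{where}\quad\Ind_{L_n}^GE_n=\bigoplus_{g\in G/L_n}gE_n.\]
The embedding $M\to\Ind_{L_0}^GE_0$ extends to $V$. Hence $E$ contains a non-zero $\fh$-finite vector $w$.

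An open and closed set $X\subseteq G/L$ is a union of sets $gL_n/L$ when $n$ is large. The projections onto the corresponding summands $gE_n$ are compatible as $n$ grows, and they define an operator $\epsilon_X$ on $E$. These operators are additive in $X$ and satisfy $\epsilon_X\epsilon_{X'}=\epsilon_{X\cap X'}$ and $g\epsilon_X=\epsilon_{gX}g$. Let $Y$ be the set of $x\in G/L$ such that $\epsilon_Xw\ne0$ whenever $x\in X$. By compactness, $\epsilon_Xw=0$ if $X\cap Y=\emptyset$. In particular $Y$ is not empty.

(a) Let $gL\in Y$. Put $\fh'=\Ad(g^{-1})\fh$ and
\[w_n:=\epsilon_{L_n/L}(g^{-1}w).\]
This vector is non-zero, and it is $\fh'$-finite because $\epsilon_{L_n/L}$ is $KG_n$-linear. For large $n$ it lies in $E_n$, so $KL_n\cdot w_n$ has non-zero intersection with $M_n$. The module $KL_n\cdot w_n$ is a finite sum of $L$-translates of $KG_n\cdot w_n$. One of these translates therefore has a subquotient isomorphic to $S_n$ in $\cC(G_n)$. Since $L$ fixes the class of $S_n$, so does $KG_n\cdot w_n$.

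Thus $\fh'$ is attached to the tower. By Theorem \ref{s2.3} it lies in an ideal $\fk$ of $\fl$ with $\codim\fl\le d\le\codim\fk$. As $\fk$ contains a rigid subalgebra, it is its own normaliser. So $\fk=\fl$ and $d=\codim\fl$.

(b) We have just shown that $\fh\subseteq\Ad(g)\fl$ for every $gL\in Y$. By Lemma \ref{s1.5}, $Y$ is finite. Hence the sequence $w_n$ is eventually constant, with value $u\ne0$, and $u\in E_n$ for all large $n$. Decomposing $\mu\in KG$ along the cosets $gL_n$, we see that
\[\epsilon_X(\mu u)=(\epsilon_X\mu)u.\]
So the annihilator of $u$ in $KG$ is stable under all $\epsilon_X$, and Lemma \ref{s1.4}(a) gives
\[KG\cdot u\cong\Ind_L^G(KL\cdot u).\]
For large $n$ the module $KG\cdot u$ has non-zero intersection with $\Ind_{L_n}^GM_n$. The latter is critical and contains $M$, so $N:=KG\cdot u\cap M$ is non-zero. Since $d(N)=\codim\fl$, Lemma \ref{s1.4}(c) completes the proof.
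\end{proof}

\subsection{Proof of Theorem A}\label{s3.2}
Every non-zero subquotient of $V$ has a critical submodule. By Proposition \ref{s3.1} it therefore has a non-zero submodule that embeds in some $\Ind_L^GW$ with $W$ finite dimensional. Conjugating the pair $(L,W)$ does not change the induced module, so we may assume that $\fl\supseteq\fh$. Factor out this submodule and repeat. The process stops because $V$ is noetherian.\qed

\subsection{Proof of Theorem B}\label{s3.3}
We first show by induction on $\lambda:=\lambda(\fg,\fh)$ that $\Kdim\Ind_H^GW\le\lambda$ whenever $\fh$ is rigid and $W$ is finite dimensional. If $\lambda=0$ the module is finite dimensional. In general it has dimension at most $\codim\fh$. By additivity of multiplicities, almost all factors in a descending chain of submodules have dimension less than $\codim\fh$. Theorem A filters such a factor by non-zero submodules of modules $\Ind_L^GW'$ with $\fl\supseteq\fh$, and Lemma \ref{s1.4}(c) shows that $\fl\ne\fh$. Now $\fl$ is rigid and $\lambda(\fg,\fl)<\lambda$. So almost all factors have Krull dimension less than $\lambda$, as required.

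The reverse inequality is a relative form of the lower bound in \cite{A1}, and holds for every $\fh$. The Krull dimension of a module is unchanged by restriction to $G_n$ \cite[\S10.1]{MR}. Let $W\ne0$ be a finite dimensional $KH$-module on which an open subgroup of $H$ acts trivially. For large $n$, the restriction of $\Ind_H^GW$ to $G_n$ is a finite direct sum of conjugates of $K[[G_n/\exp(p^n\fh_0)]]$. So its Krull dimension $\kappa(\fh)$ depends only on $\fh$.

Given $\fh\subsetneq\fl$, take $H=\exp(\fh_0)$ and $L=\exp(\fl_0)$. The kernels of the maps $K[[L/H]]\to K[L/L^{p^m}H]$ form a strictly descending chain. Inducing it to $G$ gives an infinite chain in $K[[G/H]]$ whose factors all have Krull dimension $\kappa(\fl)$. Hence $\kappa(\fh)>\kappa(\fl)$, and so $\kappa(\fh)\ge\lambda(\fg,\fh)$.\qed

\subsection{Proof of Corollary \ref{s0.3}}\label{s3.4}
(a) Let $d=\codim\fh$. By Lemma \ref{s1.4}, $K[[G/H]]$ is pure of dimension $d$. The graded module of $k[[G/H]]$ is a quotient of a polynomial ring in $d$ variables, so its multiplicity is $1$. Hence every proper quotient of $K[[G/H]]$ has dimension less than $d$. If $\fh$ is an ideal, then $d=1$ and we are done. Otherwise $\fh$ is rigid. In the filtration of a proper quotient given by Theorem A, only $\fl=\fg$ can occur, by Lemma \ref{s1.4}(c). So the quotient is finite dimensional.

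(b) We claim that $\lambda(\fg,\ft)=\dim\fb$. Adding the positive root spaces one at a time, from the highest down, and then passing through the parabolic subalgebras gives a chain of this length. Conversely, a subalgebra containing $\ft$ is given by a closed set of roots $R$. Put
\[\nu(R)=\tfrac12|R\cup-R|+\operatorname{rank}(R\cap-R).\]
If $R\subsetneq R'$ and $R\cup-R=R'\cup-R'$, then $R$ meets the root system $R'\cap-R'$ in a proper parabolic subset, so $R\cap-R$ has smaller rank. Thus $\nu$ is strictly increasing. Its values lie between $0$ and $\dim\fb$, which proves the claim. By Theorem B, $\Kdim\Fp[[G/T]]=\dim\fb$.

The left ideals normalised by $T$ are the $\Omega_{G\times T}$-submodules of $\Omega_G$, with $T$ acting on the right. Let $t_1,\dots,t_s$ be a $\Zp$-basis of $T$. The elements $(1,t_i)-1$ are central and lie in the Jacobson radical of $\Omega_{G\times T}$. By exactness of induction they form a regular sequence on $\Omega_G$, with quotient $\Fp[[G/T]]$. It remains to recall that $\Kdim N=\Kdim(N/zN)+1$ when such an element $z$ acts injectively on a finitely generated module $N\ne0$. The chain $z^iN$ gives one inequality. For the other, submodules of $N$ are $z$-adically closed, so passing to associated graded submodules of $(N/zN)[Z]$ preserves strict inclusions. That polynomial module has Krull dimension $\Kdim(N/zN)+1$ \cite[Chapter 15]{GW}.\qed

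\section{A counterexample to the Krull dimension conjecture}

To prove Theorem C we need a finitely generated torsion module with a descending chain that has infinitely many infinite dimensional factors. Modules of dimension one for the quaternion group are known from global constructions \cite{P,HW}. The construction below is local and explicit, and it works for every $p$.

\subsection{An invariant power series}\label{s4.1}
In this section $k=\mathbb F_{p^2}$. Let $\mathcal F$ be the reduction to $k$ of the Lubin--Tate formal $W(k)$-module with logarithm $\sum_{i\ge0}(-p)^{-i}X^{p^{2i}}$. Its endomorphism ring is the maximal order $\cO_D=W(k)[\Pi]$. Here $\Pi(X)=X^p$, $\Pi^2=-p$, and $\Pi b=\overline b\,\Pi$ for $b\in W(k)$, where the bar denotes Frobenius. The Teichm\"uller lift $[\alpha]$ acts as $\alpha X$. We write $g(X)$ for the power series attached to $g\in\cO_D$.

Let $C\supseteq k$ be a complete algebraically closed non-archimedean field, let $\fm_C$ be the maximal ideal of its valuation ring, and let $B$ be its Fargues--Fontaine ring, with Frobenius $\varphi$. Let $\mathrm E(X)=1+X+\cdots$ be the Artin--Hasse exponential. We use two facts from \cite[\S4.4]{FF}.
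\begin{itemize}
\item The map $\ell(u)=\sum_{i\in\mathbb Z}(-p)^{-i}[u^{p^{2i}}]$ is a $W(k)$-linear map $\mathcal F(\fm_C)\to B$.
\item The map $u\mapsto\log[u]$ is an injective continuous homomorphism $1+\fm_C\to B$, and $\log[\mathrm E(z)]=\sum_{t\in\mathbb Z}p^{-t}[z^{p^t}]$ for $z\in\fm_C$.
\end{itemize}
Let $R$ be the completion of $k[x^{1/p^\infty},y^{1/p^\infty}]$ for the valuation given by the lowest total degree, and choose $C$ to contain $R$ as a valued subring. Put
\[z_s:=x^{p^{-s}}y^{p^{s+1}},\qquad\delta(x,y):=\prod_{s\in\mathbb Z}\mathrm E(z_s)^{(-1)^s}\in R.\]
This is a form of the determinant pairing on the universal cover of $\mathcal F$; compare \cite[\S2]{W}.

\begin{lem}
$\delta(g(x),g(y))=\delta(x,y)$ for all $g\in\SL_1(D)$.
\end{lem}

\begin{proof}
Multiplying out the series gives
\[\ell(x)\,\varphi\ell(y)-\varphi\ell(x)\,\ell(y)=\sum_{s,t\in\mathbb Z}(-1)^sp^{-t}[z_s^{p^t}]=\log[\delta(x,y)].\]
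The first product supplies the terms with $s\equiv t\pmod 2$, and the second supplies the others. The same identity holds with any two elements of $\fm_C$ in place of $x$ and $y$. We have $\ell\circ\Pi=\varphi\ell$ and $\varphi^2\ell=-p\ell$. So for $g=b+c\Pi$,
\[\ell\circ g=b\,\ell+c\,\varphi\ell,\qquad\varphi\ell\circ g=-p\overline c\,\ell+\overline b\,\varphi\ell.\]
The determinant of this substitution is the reduced norm $b\overline b+pc\overline c=1$.
\end{proof}

\subsection{A cocycle}\label{s4.2}
Define
\[\sigma(x):=\prod_{s\ge0}\mathrm E\big(x^{p^{-s}+p^{s+1}}\big)^{(-1)^s},\qquad c_g(x):=\frac{\sigma(g(x))}{\sigma(x)}.\]

\begin{lem}
Let $g\in\SL_1(D)$.
\begin{enumerate}[(a)]
\item $c_g\in1+xk[[x]]$.
\item Let $n=2m+1$ and $q=2p^{m+1}$, where $m\ge0$. If $g(x)\equiv x+\alpha x^{p^n}\pmod{x^{p^n+1}}$ with $\alpha\in k$, then
\[c_g\equiv1+(-1)^m\alpha^{p^{-m}}x^q\pmod{x^{q+1}}.\]
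\end{enumerate}
\end{lem}

\begin{proof}
(a) Write $\delta=\delta_+\delta_-$, where the products are over $s\ge0$ and $s<0$ respectively. By Lemma \ref{s4.1},
\[\frac{\delta_+(g(x),g(y))}{\delta_+(x,y)}=\frac{\delta_-(x,y)}{\delta_-(g(x),g(y))}.\]
Only integral powers of $y$ occur on the left, and only integral powers of $x$ occur on the right. So both sides lie in $k[[x,y]]$, and they have constant term $1$. Now set $y=x$.

(b) Write $g(x)=x(1+\theta)$, where $\theta=\alpha x^{p^n-1}+\cdots$, and let $t_s=x^{p^{-s}+p^{s+1}}$. Then
\[t_s(g(x))-t_s=t_s\big((1+\theta^{p^{-s}})(1+\theta^{p^{s+1}})-1\big)=\alpha^{p^{-s}}x^{p^{s+1}+p^{n-s}}+\cdots,\]
where the dots denote terms of higher degree. So the $s$-th factor of $c_g$ is
\[1+(-1)^s\alpha^{p^{-s}}x^{p^{s+1}+p^{n-s}}+\cdots.\]
The exponent equals $q$ when $s=m$ and is strictly larger for all other $s$.
\end{proof}

\subsection{Proof of Theorem C}\label{s4.3}
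A two dimensional subalgebra of $\fg$ would be a Borel subalgebra, and its derived algebra would contain a non-zero nilpotent element of $D$. So $\lambda(\fg)=2$. Also $\Kdim\Omega_G\le\dim G=3$ by \cite{A1}. Krull dimension is unchanged on passing to an open subgroup, so we may take $G=G_0=\exp(\cL)$, where $\cL$ consists of the elements of trace zero in $p^2\cO_D$.

For $g\in G$ put $\overline g=\Pi g\Pi^{-1}$. The series $\overline g(X)$ is obtained from $g(X)$ by raising the coefficients to the $p$-th power. Let $g^{-1}$ act on $R$ by the substitution $(x,y)\mapsto(g(x),\overline g(y))$. By Lemma \ref{s4.2}(a), this action preserves
\[M:=\sigma(x)\sigma(y)\,k[[x,y]].\]
We identify $M$ with $k[[x,y]]$, so that
\[g^{-1}\cdot f=c_g(x)\,c_{\overline g}(y)\,f(g(x),\overline g(y)).\]
By Lemma \ref{s4.2}(b), each finite quotient $M/(x,y)^NM$ is fixed by an open subgroup. So $M$ is a compact $\Omega_G$-module.

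Let $m\ge2$, and let $n$ and $q$ be as in that lemma, so that $q<p^n-1$. For $\alpha\in k$, the element $g=\exp([\alpha]\Pi^n)$ lies in $G_{m-2}$ and satisfies $g(x)\equiv x+\alpha x^{p^n}\pmod{x^{p^n+1}}$. If $f$ is homogeneous, then $f(g(x),\overline g(y))-f$ has order at least $\deg f+p^n-1$. Hence
\[(g^{-1}-1)\cdot f=(\beta x^q+\beta^py^q)f+\text{terms of higher degree},\]
where $\beta=(-1)^m\alpha^{p^{-m}}$. As $\alpha$ runs over $k$, the vectors $(\beta,\beta^p)$ span $k^2$. So the leading forms of the closed $k$-subspace $\sum_\alpha(g^{-1}-1)M$ include the whole ideal $(x^q,y^q)$, and
\[\dim_kM_{G_{m-2}}\le q^2=4p^{2m+2}.\]
By the topological Nakayama lemma, $M$ is finitely generated over $\Omega_G$. By \S\ref{s1.2} we have $d(M)\le2$, so $M$ is a torsion module.

The subspaces $y^iM$ are submodules. Each factor $y^iM/y^{i+1}M$ is infinite dimensional and noetherian, so it is not artinian. Hence $\Kdim M\ge2$. A finitely generated torsion module over a noetherian domain has smaller Krull dimension than the ring \cite[\S6.3]{MR}. Therefore $\Kdim\Omega_G\ge3$.\qed

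\medskip
The gap can be made arbitrarily large. For uniform groups $G$ and $G'$, induction from $G$ to $G\times G'$ is exact and sends the unique simple $\Omega_G$-module to $\Omega_{G'}$. So it raises Krull dimension by at least $\Kdim\Omega_{G'}$. For a product of $s$ copies of the group above, the Krull dimension is therefore $3s$, while $\lambda=2s$.

\section{Invariant linear forms on admissible representations}

\subsection{Submodules with pure quotient}\label{s5.1}
We return to general $G$ and $K$. If $\fl$ is rigid, then its normaliser $N_G(\fl)$ has Lie algebra $\fl$.

\begin{lem}
Let $\fl_1,\dots,\fl_s$ be rigid subalgebras of codimension $d$, no two of which are $G$-conjugate. Let $W_i$ be a finite dimensional module over $L_i:=N_G(\fl_i)$, and put $I=\bigoplus_i\Ind_{L_i}^GW_i$. Let $J$ be a submodule such that $I/J$ has no non-zero submodule of dimension less than $d$. Then $J=\bigoplus_i\Ind_{L_i}^GW_i'$ for some submodules $W_i'\subseteq W_i$.
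\end{lem}

\begin{proof}
Identify $G/L_i$ with the conjugacy class of $\fl_i$. Over $KG_n$ we have $I=\bigoplus_X\epsilon_XI$, where $X$ runs over the $G_n$-orbits in the union of these classes. For any $\fl\in X$, the summand $\epsilon_XI$ is generated by $\fl$-finite vectors.

Suppose that $\epsilon_XI$ and $\epsilon_{X'}I$ have a common composition factor in $\cC(G_n)$. Then they have a common critical subquotient of dimension $d$. Choose a Clifford tower for it and apply Proposition \ref{s3.1}(a) to the group $G_n$. The Lie algebra of the tower has codimension $d$ and contains a member of $X$ and a member of $X'$. It is equal to both, so $X=X'$.

It follows that the inclusion $J\subseteq\bigoplus_X\epsilon_XJ$ is an isomorphism in $\cC(G_n)$. By the hypothesis on $I/J$ it is an equality. This holds for all $n$, so Lemma \ref{s1.4}(a) applies.
\end{proof}

\subsection{Proof of Theorem D}\label{s5.2}
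By restriction of scalars we may assume that the base field is $\Qp$. Let $G$ be a compact open subgroup of $\cG$ and put $V=\pi^*$. Duality is an anti-equivalence between admissible representations of $G$ and finitely generated $KG$-modules; in characteristic zero this is \cite[Theorem 3.5]{ST}. So $V$ has no proper non-zero $\cG$-stable submodule. Put $d=d(V)$, and call a module \emph{small} if all its finitely generated submodules have dimension less than $d$. The largest small submodule of $V$ is independent of $G$, so it is $\cG$-stable and hence zero.

Define $\widehat V$, inside an injective hull of $V$, by requiring $\widehat V/V$ to be the largest small submodule of the quotient. Then
\[\Hom(N,\widehat V)=\Ext^1(N,\widehat V)=0\quad\text{for all small }N.\]
The same holds over every open subgroup $U$ of $G$, because $\Ind_U^G$ is exact and preserves smallness. So a $KU$-linear map to $\widehat V$ extends uniquely along any inclusion with small cokernel. In particular each $g\in\cG$ extends uniquely to an automorphism of $\widehat V$ that is semilinear for conjugation by $g$ on sufficiently small open subgroups. By uniqueness, this defines an action of $\cG$ on $\widehat V$.

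Apply Theorem A to the submodule generated by a non-zero $\fh$-finite vector. We find a non-zero submodule $N$ of $V$ that embeds in $\Ind_L^GW_0$, where $\fl$ is rigid and $W_0$ is finite dimensional. By Lemma \ref{s1.4}, $\codim\fl=d$. Inducing in stages, we may assume that $L=N_G(\fl)$. By Lemma \ref{s5.1}, the largest submodule $J\supseteq N$ of $\Ind_L^GW_0$ with $J/N$ small is induced from a submodule of $W_0$. The inclusion $N\to\widehat V$ extends to $J$. Hence the space $W$ of $\fl$-finite vectors in $\widehat V$ is non-zero. It is stable under $Q:=N_{\cG}(\fl)$.

For $x=gQ\in\cG/Q$, put $W_x=gW$ and $L_x=G\cap gQg^{-1}$. Then $W_x$ is the space of $\Ad(g)\fl$-finite vectors, so it is a union of finite dimensional $KL_x$-modules. Consider the natural map
\[\Psi:\bigoplus_{x\in G\backslash\cG/Q}\Ind_{L_x}^GW_x\longrightarrow\widehat V.\]
Restrict $\Psi$ to finitely many $x$ and to finite dimensional submodules of the $W_x$. By Lemma \ref{s5.1}, the kernel is then induced from subspaces of the $W_x$. These subspaces are zero because $W_x\subseteq\widehat V$. So $\Psi$ is injective.

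In $\cC(G)$, every finitely generated submodule of $\widehat V$ has length at most that of $V$. Hence $W$ is finite dimensional and $G\backslash\cG/Q$ is finite, so $\cG/Q$ is compact. The source of $\Psi$ is thus the dual of the continuous induction $\Pi$ of $W^*$ from $Q$ to $\cG$. The map $\Psi$ is $\cG$-equivariant on the spaces $W_x$, $x\in\cG/Q$, and these generate $\Pi^*$ over every open subgroup of $G$. So $\Psi$ is $\cG$-equivariant. Its image meets the essential submodule $V$ non-trivially, and therefore contains $V$. Dually, $\pi$ is a quotient of $\Pi$.

Finally, $Q$ is the group of rational points of the algebraic normaliser $\mathbf Q$ of $\fl$. Since $\cG/Q$ is compact, $\mathbf Q$ contains a maximal connected split soluble subgroup \cite[Proposition 9.3]{BT}. As our group is quasi-split, $\mathbf Q^\circ$ contains the unipotent radical of a Borel subgroup. The normaliser of such a subgroup is parabolic, and the normaliser of $\mathbf Q^\circ$ is $\mathbf Q$.\qed

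\end{document}
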